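\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Oc}{\mathcal O}
\newcommand{\ind}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}

\title[Sharp power loss without convexity]{Sharp power loss for the local Mizohata--Takeuchi estimate without convexity}
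\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal power loss in the local Mizohata--Takeuchi estimate over all compact $C^2$ hypersurfaces in $\R^{d+1}$. The exponent is $1/2$ for $d=1$, and it is the trivial exponent $1$ for every $d\ge2$. For $C^s$ hypersurfaces, a power saving holds without any curvature assumption precisely when $s>d$, and the optimal exponent is $d/s$ on an interval beyond this threshold. We also determine the exponent of a generic closed $C^2$ hypersurface. It is $d/(d+2)$, $d/(d+1)$ or $1$, according to the null subspaces of the second fundamental form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent\textbf{Background.}
Let $\Sigma$ be a compact $C^2$ hypersurface in $\R^{d+1}$ with surface measure $\sigma$. Its extension operator is
\[
\Ec_\Sigma f(z)=\int_\Sigma f(\zeta)e(z\cdot\zeta)\dd\sigma(\zeta),\qquad e(y)=e^{2\pi iy}.
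\]
For a weight $w\ge0$, let $\|Xw\|_\infty$ be the supremum of $\int_\ell w$ over all lines $\ell$. Let $\Cc_\Sigma(R)$ be the least constant such that
\[
\int|\Ec_\Sigma f|^2w\le\Cc_\Sigma(R)\,\|Xw\|_\infty\|f\|_{L^2(\Sigma)}^2
\]
for all $f$ and all weights supported in the ball $B_R$, and put
\[
\alpha_\Sigma=\limsup_{R\to\infty}\frac{\log\Cc_\Sigma(R)}{\log R}.
\]
Plancherel's theorem gives the trivial bound $\alpha_\Sigma\le1$. Questions of Stein \cite{Stein} on weighted multiplier estimates, and of Mizohata and Takeuchi on Schr\"odinger equations (see \cite{BRV}), led to the following prediction. It involves no curvature hypothesis, and it is true for pieces of hyperplanes.

\begin{conjecture}[Local Mizohata--Takeuchi conjecture]\label{conj:MT}
Every compact $C^2$ hypersurface has $\alpha_\Sigma=0$.
\end{conjecture}

\vspace{.3cm}
\noindent\textbf{The size of the failure.}
Cairo \cite{Cairo} showed that $\Cc_\Sigma(R)$ grows at least logarithmically unless $\Sigma$ is flat. Cairo and Zhang \cite{CZ} then disproved Conjecture \ref{conj:MT}: every compact $C^k$ hypersurface has arbitrarily small $C^k$ perturbations with $\alpha_\Sigma\ge d/(d+k)$. Fenves \cite{Fenves} studied the genericity of such losses. Most recently, Cairo, Fenves, Kova\v c, Oliveira, Zakharov and Zhang \cite{CFKOZZ} proved that $\alpha_\Sigma>0$ for every $C^{2,\beta}$ hypersurface whose second fundamental form does not vanish identically.

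What remains is to find the estimate that is true in place of the conjecture. For strictly convex $C^2$ hypersurfaces with nonvanishing curvature, Carbery, Iliopoulou and Wang \cite{CIW} proved $\alpha_\Sigma\le d/(d+2)$, which matches \cite{CZ}. Kim and Wang \cite{KW} obtained the same exponent for the hyperbolic paraboloid in $\R^3$; see \cite{Ortiz} for the cone. The value $d/(d+2)$ has accordingly been described as the exponent of a generic $C^2$ hypersurface \cite[Sections 1 and 5]{CFKOZZ}.

We show that the answer is different once convexity is dropped. Our first result concerns the worst case at a given regularity.

\begin{theorem}\label{thm:regularity}
For every $d\ge1$ there is $c_d>0$, with $c_1=2/3$ and $c_2=1/3$, such that the following hold for all real $s\ge2$.
\begin{enumerate}[label=(\alph*)]
\item There is a closed $C^s$ hypersurface $\Sigma\subseteq\R^{d+1}$ with
\[
\Cc_\Sigma(R)\ge R^{\min\{1,\,d/s\}-o(1)}\qquad\text{as }R\to\infty.
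\]
\item Every compact $C^s$ hypersurface $\Sigma\subseteq\R^{d+1}$ satisfies
\[
\alpha_\Sigma\le\max\{d/s,\ 1-c_d\}.
\]
\end{enumerate}
Hence, for $2\le s\le d/(1-c_d)$, the largest value of $\alpha_\Sigma$ over compact $C^s$ hypersurfaces is exactly $\min\{1,d/s\}$.
\end{theorem}

Thus, in the generality of Conjecture \ref{conj:MT}, the trivial exponent cannot be lowered at all, already in $\R^3$. In the class $C^{2,\beta}$ of \cite{CFKOZZ}, the optimal exponent is $\min\{1,d/(2+\beta)\}$. On the other hand, every $C^s$ hypersurface with $s>d$ admits a power saving, whatever its signature and however degenerate it is. We are not aware of an earlier saving for general smooth hypersurfaces with $d\ge2$.

The number $d/s$ comes from the Morse--Sard theorem. By Yomdin's quantitative version \cite{Yomdin}, the critical values of a $C^s$ function on $[0,1]^d$ can be covered by $O(R^{d/s})$ intervals of length $1/R$. Constructions going back to Whitney \cite{Whitney} show that this exponent is sharp.

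Our second result identifies the generic exponent. The \emph{null index} of a quadratic form is the largest dimension of a subspace on which it vanishes. Equivalently, it is the smallest codimension of a subspace on which the form is definite. Take the largest null index of the second fundamental form over all points of $\Sigma$, and let $m_\Sigma\in\{0,1,2\}$ be the minimum of this number and $2$.

\begin{theorem}\label{thm:generic}
Every compact $C^2$ hypersurface $\Sigma\subseteq\R^{d+1}$ satisfies
\begin{equation}\label{eq:trichotomy}
\alpha_\Sigma\le\frac{d}{d+2-m_\Sigma}.
\end{equation}
Equality holds on a residual subset of the space of $C^2$ embeddings of any closed $d$-manifold in $\R^{d+1}$.
\end{theorem}

The case $m_\Sigma=0$ is due to \cite{CIW,CZ}, and the other two cases are new. In $\R^3$, points where the second fundamental form vanishes can be removed by a small perturbation. A generic closed $C^2$ surface therefore has exponent $1/2$ if it is positively curved, and exponent $2/3$ otherwise.

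The lower bounds use the positive definite weights of \cite{Cairo} and random progressions of high rank, as in \cite{CZ}. The new step is to perturb the hypersurface at many scales at once, in the manner of Whitney's example. The upper bounds combine decoupling, a broad--narrow induction and Yomdin's theorem for polynomials. We do not determine $\alpha_\Sigma$ for the sphere or the paraboloid; those problems remain open.

\vspace{.3cm}
\noindent\textbf{Outline of the paper.}
Section \ref{sec:outline} describes the argument. Section \ref{sec:transfer} reduces the lower bounds to the existence of suitable progressions, and Section \ref{sec:scramble} constructs them. Section \ref{sec:upper} contains two upper bounds under nondegeneracy assumptions. Both theorems are deduced in Section \ref{sec:main}. The known results that we use as tools are stated in Appendix \ref{app:tools}.

\vspace{.3cm}
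\noindent\textbf{Notation.}
Throughout, $n=d+1$. Points of $\R^n$ are written $z=(x,t)$ and frequencies $(\xi,\tau)$. The \emph{spectrum} of a function is the support of its Fourier transform. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Constants may always depend on $d$ and $s$. For noninteger $s$, $C^s$ is the usual H\"older class. A compact hypersurface with boundary is assumed to lie in the interior of a larger one of the same class. \emph{Closed} means compact, connected and without boundary. A \emph{slab} is the region between two parallel hyperplanes.

\section{Outline of the argument}\label{sec:outline}

Steps (1)--(3) give the lower bounds, and Steps (4)--(6) give the upper bounds. In this section we ignore factors of $R^{o(1)}$.

\begin{enumerate}[label=(\arabic*),itemsep=.2cm]
\item \underline{\textit{Reduction to progressions.}} Suppose that a generalised arithmetic progression has few points in every slab of width $1/R$. Then $\Cc_\Sigma(R)$ is at least the number of its points on $\Sigma$ (Proposition \ref{prop:transfer}). An ordinary grid can have many points on $\Sigma$, but it also has rich hyperplanes.

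\item \underline{\textit{Scrambling the digits.}} Write the grid points in a large base $M$. A digit of level $j$ is, on a large subset of the grid, a function that varies at scale $M^{-j}$. We may therefore move each point by $M^{-sj-2}$ times that digit times a random vector, and the resulting map is $C^s$-close to the identity. The image is still a progression. For a grid with $N_l$ points in the $l$th coordinate, there are now no rich slabs at the scale
\[
R=\max\{N_1\cdots N_n,\ N_1^s,\dots,N_n^s\}
\]
(Proposition \ref{prop:scramble}).

\item \underline{\textit{Choosing the grid.}} An $m$-plane contains an $N\times\dots\times N$ grid with $N^m$ points, which gives the exponent $\min\{1,m/s\}$. For $s=2$, an uneven grid on a parabolic cylinder gives $d/(d+1)$.

\item \underline{\textit{At most one null direction.}} We use trivial decoupling in one variable and the Bourgain--Demeter theorem in the others. This gives \eqref{eq:trichotomy} (Proposition \ref{prop:null}).

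\item \underline{\textit{Finite type.}} With two null directions, Step (3) rules out any saving that is stable under $C^2$ perturbations. We induct instead on the dimension of an affine subspace near which the velocities $\nabla\phi$ lie. Yomdin's theorem shows that, in suitable frequency boxes, the values of $\phi$ cluster as if the graph had boundedly many flat sheets. This permits a multilinear estimate on the planes spanned by the rays (Proposition \ref{prop:type}).

\item \underline{\textit{A stopping time.}} A $C^s$ graph splits into at most $h^{-d}$ pieces of each dyadic size $h\ge R^{-1/s}$. Each piece is either flat or rescales to a graph of finite type at scale $Rh^s$. Summing the estimates from Steps (4)--(5) gives Theorem \ref{thm:regularity}(b).
\end{enumerate}

\section{A transfer argument}\label{sec:transfer}

This section carries out Step (1). The proposition is a version of the reductions in \cite{Cairo,CZ,CFKOZZ}. Write $[M]=\{0,\dots,M-1\}$.

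\begin{prop}\label{prop:transfer}
Let $M,D$ be positive integers, let $R,L\ge1$, and let $g\colon\Z^D\to\R^n$ be a homomorphism. Suppose that every slab of width $1/R$ contains $g(b)$ for at most $L$ values of $b\in[2M]^D$. Let $A\subseteq[M]^D$ and $\zeta_0\in\R^n$ be such that the caps
\[
\Sigma_a=\Sigma\cap B(\zeta_0+g(a),1/R),\qquad a\in A,
\]
have measure at least $cR^{-d}$. Then $\Cc_\Sigma(R)\gtrsim c\,2^{-D}L^{-2}\,\#A$.
\end{prop}

\begin{proof}
Fix an even function $\chi\in C_c^\infty(B_1)$ with $\chi\ge0$, $\hat\chi\ge0$, and $\hat\chi\ge1$ on $B_2$. Set
\[
f=\sum_{a\in A}\frac{\ind_{\Sigma_a}}{\sigma(\Sigma_a)},\qquad
w(z)=\chi(z/R)\Big|\sum_{b\in[2M]^D}e(z\cdot g(b))\Big|^2.
\]
A point lies in at most $2L$ caps, so $\|f\|_2^2\le2c^{-1}LR^d\,\#A$.

Expand $\int|\Ec_\Sigma f|^2w$ as a sum over $(a,a',b,b')$. Each term is the average of
\[
R^n\hat\chi\big(R(\zeta-\zeta'+g(b)-g(b'))\big)
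\]
over $(\zeta,\zeta')\in\Sigma_a\times\Sigma_{a'}$. It is nonnegative, and it is at least $R^n$ if $a+b=a'+b'$. For each pair $(a,a')$ this equation has at least $M^D$ solutions. Hence
\[
\int|\Ec_\Sigma f|^2w\ge R^nM^D(\#A)^2.
\]
Finally, on a line $\ell$ with unit direction $v$, integration by parts gives
\[
\int_\ell w\lesssim R\sum_{b,b'}\big(1+R|v\cdot(g(b)-g(b'))|\big)^{-2}\lesssim RL(2M)^D.
\]
The proposition follows from these three estimates.
\end{proof}

\begin{rmk}\label{rmk:caps}
We will have $\Sigma=F(\Sigma_0)$, where $\Sigma_0$ is fixed and $F$ is $C^1$-close to the identity. The points $\zeta_0+g(a)$ will be images of points of a fixed compact subset of the interior of $\Sigma_0$. The hypothesis on the caps then holds with a uniform $c$.
\end{rmk}

\section{Scrambling a grid}\label{sec:scramble}

We turn to Step (2). Fix $s\ge2$ and nonnegative integers $J_1,\dots,J_n$, not all zero. Put
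\begin{equation}\label{eq:parameters}
D=\sum_lJ_l,\qquad T=\max\{D,\ s\max_lJ_l\},\qquad\kappa=\lceil C_0\sqrt T\rceil.
\end{equation}
Here $C_0=C_0(d,s)$ is so large that $\kappa(\kappa-s-2)>d(T+\kappa)$ whenever $T\ge1$.

\begin{prop}\label{prop:scramble}
Let $M$ be a multiple of $4$ that is sufficiently large in terms of $T$, and let
\[
A_0\subseteq[0,1)^n\cap\prod_{l=1}^nM^{-J_l}\Z.
\]
There are a smooth map $\Psi\colon\R^n\to\R^n$, a homomorphism $g\colon\Z^D\to\R^n$ and a set $A\subseteq[M]^D$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\|\Psi\|_{C^s}\lesssim_TM^{-1}$.
\item $\#A\ge4^{-D}\#A_0$ and $g(A)\subseteq(\id+\Psi)(A_0)$.
\item Every slab of width $M^{-T-\kappa}$ contains $g(b)$ for at most $(2M)^\kappa$ values of $b\in[2M]^D$.
\end{enumerate}
\end{prop}

Index the coordinates of $\Z^D$ by the pairs $i=(l,j)$ with $1\le j\le J_l$, and call $j$ the \emph{level} of $i$. Order the indices so that the level is nondecreasing. A point $z\in A_0$ has digits $a_i(z)\in[M]$, defined by $z_l=\sum_ja_{(l,j)}(z)M^{-j}$.

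\begin{lemma}\label{lem:digits}
There is $A_1\subseteq A_0$ with $\#A_1\ge4^{-D}\#A_0$ and with the following property. For each $i=(l,j)$ there is a smooth function $\gamma_i\colon\R\to\R$ such that
\[
\gamma_i(z_l)=a_i(z)\quad(z\in A_1),\qquad\|\gamma_i\|_{C^s}\lesssim M^{1+sj}.
\]
\end{lemma}

\begin{proof}
Split $[M]$ into four equal intervals. By pigeonholing, choose $A_1$ so that each digit stays in one of them. Suppose that $z,z'\in A_1$ have different $i$th digits. Let $j'\le j$ be the first level at which the digits of $z_l$ and $z'_l$ differ. Then
\[
|z_l-z_l'|\ge M^{-j'}-\frac M4\sum_{k>j'}M^{-k}\ge\frac12M^{-j}.
\]
So there is a well-defined function equal to $a_i(z)$ within distance $M^{-j}/8$ of each $z_l$, $z\in A_1$, and equal to zero elsewhere. Mollify it at scale $M^{-j}/8$.
\end{proof}

Let $h_i$ be independent random vectors, uniformly distributed in the unit ball of $\R^n$. With $\mathbf e_l$ the standard basis, define
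\begin{equation}\label{eq:Psi}
\Psi(z)=\sum_{i=(l,j)}M^{-sj-2}\gamma_i(z_l)h_i,\qquad
g(b)=\sum_{i=(l,j)}b_i\big(M^{-j}\mathbf e_l+M^{-sj-2}h_i\big).
\end{equation}
Put $R=M^{T+\kappa}$. The \emph{leading index} of a nonzero vector $b\in\Z^D$ is the first $i$ with $b_i\ne0$.

\begin{lemma}\label{lem:random}
With positive probability, the following holds for every unit vector $v$. The nonzero $b\in\Z^D$ with $\|b\|_\infty<2M$ and $|v\cdot g(b)|\le1/R$ have fewer than $\kappa$ distinct leading indices.
\end{lemma}

\begin{proof}
We have $|g(b)|\lesssim1$ for $\|b\|_\infty<2M$. We may therefore restrict $v$ to a net of $O(R^d)$ unit vectors, after replacing $1/R$ by $C/R$.

Fix such a $v$, and vectors $b^1,\dots,b^\kappa$ with leading indices $i_1<\dots<i_\kappa$ of levels $j_1,\dots,j_\kappa$. The variable $v\cdot h_{i_1}$ has a bounded density. It enters $v\cdot g(b^1)$ with a coefficient of modulus at least $M^{-sj_1-2}$, and it does not enter $v\cdot g(b^\nu)$ for $\nu>1$. Conditioning on the other $h_i$ and repeating, we get
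\[
\mathbb P\big(|v\cdot g(b^\nu)|\le C/R\text{ for all }\nu\big)\lesssim_T\prod_{\nu=1}^\kappa\frac{M^{sj_\nu+2}}R.
\]
At most $(4M)^{\sum_l(J_l-j+1)_+}$ vectors $b$ have a leading index of level $j$. The function $y\mapsto\sum_l(J_l-y)_++sy$ is convex, so it is at most $T$ on $[0,\max_lJ_l]$. Taking $y=j-1$ gives
\[
\sum_l(J_l-j+1)_++sj+2\le T+s+2.
\]
By the union bound, the probability of failure is at most
\[
O_T\big(R^d(M^{T+s+2}/R)^\kappa\big)=O_T\big(M^{d(T+\kappa)-\kappa(\kappa-s-2)}\big).
\]
This is less than $1$ for large $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scramble}]
Fix $h_i$ as in Lemma \ref{lem:random}, and let $A$ be the set of digit vectors $a(z)$ with $z\in A_1$. Property (i) follows from Lemma \ref{lem:digits} and \eqref{eq:Psi}. So does (ii), since $z+\Psi(z)=g(a(z))$ on $A_1$.

For (iii), let $Y\subseteq[2M]^D$ be mapped by $g$ into a slab of width $1/R$. Let $I$ be the set of leading indices of the nonzero elements of $Y-Y$. Then $\#I<\kappa$. Two distinct elements of $Y$ differ in some coordinate belonging to $I$, so $\#Y\le(2M)^{\#I}$.
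\end{proof}

\section{Upper bounds}\label{sec:upper}

This section contains Steps (4)--(5). We first introduce a form of the constant that behaves well under rescaling.

\subsection{A constant for graphs}

For a weight $w$ on $\R^n$, put
\[
\|w\|_*=\sup_{x,v\in\R^d}\int_\R w(x+tv,t)\dd t\le\|Xw\|_\infty.
\]
Let $\phi$ be a real function on $\Omega\subseteq\R^d$. Let $\Mc(\phi,\Omega,R)$ be the least constant such that
\[
\int|u|^2w\le\Mc(\phi,\Omega,R)\,R^{-1}\|w\|_*\|u\|_2^2
\]
for all weights $w$ and all $u\in L^2(\R^n)$ with $\hat u=0$ outside $\{\xi\in\Omega,\ |\tau-\phi(\xi)|\le1/R\}$. We omit $\Omega$ when it is $[0,1]^d$. Call $w$ \emph{normalised} if $0\le w\le1$ and $\|w\|_*\le1$.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item $\Mc(\phi,\bigcup_j\Omega_j,R)\le\sum_j\Mc(\phi,\Omega_j,R)$.
\item Let $S$ be an invertible affine map of $\R^d$, let $a$ be an affine function, and let $\mu\ne0$. Then $\Mc(\phi,S\Omega,R)=\Mc(\mu^{-1}(\phi\circ S-a),\Omega,|\mu|R)$.
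\item If the spectrum of $u$ lies in $\R^d\times E$, then $\int|u|^2w\le|E|\,\|w\|_*\|u\|_2^2$. In particular, $\Mc(\phi,\Omega,R)\lesssim1+R\sup_\Omega|\phi|$.
\item If $\Omega$ and $\phi$ are bounded and $R\ge1$, then it suffices, up to a constant factor, to bound $R\int|u|^2w/\|u\|_2^2$ for normalised $w$.
\item If $\Sigma$ is the graph of a $C^1$ function $\phi$ over $\Omega$, then $\Cc_\Sigma(R)\lesssim_\phi\Mc(\phi,\Omega,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), make the $\Omega_j$ disjoint, and use the triangle inequality in $L^2(w)$, Cauchy--Schwarz and Plancherel. In (ii), the dual change of variables preserves the family of nonhorizontal lines and replaces $t$ by $\mu t$. It therefore multiplies $\|w\|_*$ by $|\mu|$. Part (iii) follows from $\sup_t|u(x,t)|^2\le|E|\int|u(x,t)|^2\dd t$.

For (iv), \eqref{eq:constancy} lets us replace $w$ by $w*\omega$, where $\omega(z)=(1+|z|)^{-10n}$. Both $\|w*\omega\|_*$ and $\|w*\omega\|_\infty$ are $O(\|w\|_*)$. For (v), take $u=\psi(t/R)\Ec_\Sigma f$, where $\psi$ is a Schwartz function with spectrum in $[-1,1]$ and $|\psi|\ge1$ on $[-1,1]$. Then $\|u\|_2^2\lesssim R\|f\|_2^2$.
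\end{proof}

\subsection{At most one null direction}

\begin{prop}\label{prop:null}
Let $m\in\{0,1\}$, and let $\Hc$ be a compact set of symmetric $d\times d$ matrices of null index at most $m$. Suppose that $\phi\in C^2([-1,2]^d)$ and that $\nabla^2\phi$ takes values in $\Hc$. Then, for all $\varepsilon>0$ and $R\ge1$,
\[
\Mc(\phi,R)\lesssim R^{\frac d{d+2-m}+\varepsilon}.
\]
The constant depends only on $\Hc$, $\varepsilon$ and the modulus of continuity of $\nabla^2\phi$.
\end{prop}

After a linear change of variables and possibly a change of sign, each form in $\Hc$ becomes
\[
Q(\xi)=b\xi_1^2+\xi_2^2+\dots+\xi_d^2,
\]
with $b=1$ if $m=0$. Fix such a $Q$, and set
\[
p=\frac{d+2-m}2,\qquad\frac1p+\frac2q=1.
\]
Let $K=K(Q,\varepsilon)$ be a large power of $2$. Let $\Fc$ be the class of $\phi\in C^2([-1,2]^d)$ such that
\[
\phi(0)=0,\qquad\nabla\phi(0)=0,\qquad|\nabla^2(\phi-Q)|\le K^{-2}.
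\]
This class is preserved by the parabolic rescalings
\begin{equation}\label{eq:parabolic}
\phi\longmapsto h^{-2}\big(\phi(\xi_\theta+h\xi)-\phi(\xi_\theta)-h\nabla\phi(\xi_\theta)\cdot\xi\big),\qquad\theta=\xi_\theta+[0,h]^d\subseteq[0,1]^d.
\end{equation}
Until the end of this subsection, constants may depend on $Q$ and $\varepsilon$. The following decoupling inequality is of the kind proved in \cite{BD17}.

\begin{lemma}\label{lem:decoupling}
Let $\phi\in\Fc$, let $r$ be a power of $K^2$, and let $\theta$ range over the dyadic cubes of side $r^{-1/2}$ in $[0,1]^d$. Let $C_1=C_1(Q)$ be fixed before $K$. If $u_\theta$ has spectrum in $\{\xi\in3\theta,\ |\tau-\phi(\xi)|\le C_1/r\}$, then
\[
\Big\|\sum_\theta u_\theta\Big\|_q^2\le r^{\frac m{2p}+\varepsilon}\sum_\theta\|u_\theta\|_q^2.
\]
\end{lemma}

\begin{proof}
Suppose first that $r=K^2$. The spectra lie within $O(K^{-2})$ of the graph of $Q$. If $m=0$, then \eqref{eq:BD} gives the inequality with constant $C_\varepsilon K^\varepsilon$.

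If $m=1$, group the cubes into $K$ strips according to $\xi_1$. Interpolation between $L^2$ and $L^\infty$ separates the strips at a cost of $O(K^{1-2/q})=O(K^{1/p})$. On one strip, $b\xi_1^2$ is affine up to $O(K^{-2})$. Remove this affine function by a shear, and apply \eqref{eq:BD} in the variables $(x_2,\dots,x_d,t)$ for each fixed $x_1$. This is allowed because $q=2(d+1)/(d-1)$; for $d=1$ the step is not needed. Then integrate in $x_1$ using Minkowski's inequality.

In both cases the constant is $C_\varepsilon K^{m/p+\varepsilon}$, which is at most $K^{m/p+2\varepsilon}$ for large $K$. The general case follows by iterating with \eqref{eq:parabolic}.
\end{proof}

We next pass to a weighted estimate of the type in \cite{CIW}. An \emph{$R$-tube} is a translate of
\[
\{(x,t):|x+t\nabla\phi(\xi)|\le R^{1/2},\ |t|\le R\},\qquad\xi\in[0,1]^d.
\]
Let $[w]_R$ be the supremum of $(|U|^{-1}\int_Uw^p)^{1/p}$ over all $R$-tubes $U$. Let $\Wc(R)$ be the least constant such that
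\[
\int|u|^2w\le\Wc(R)\,[w]_R\|u\|_2^2
\]
for all $\phi\in\Fc$, all $w$, and all $u$ as in the definition of $\Mc(\phi,R)$. By \eqref{eq:constancy} at unit scale, $\Wc(R)\lesssim R^n$.

\begin{lemma}\label{lem:weighted}
If $r$ is a power of $K^2$, then $\Wc(r^2)\lesssim r^{\frac m{2p}+\varepsilon}\,\Wc(r)$.
\end{lemma}

\begin{proof}
Take $u$ as in the definition of $\Wc(r^2)$. Write $u=\sum u_\theta$, using sharp frequency cutoffs to cubes of side $r^{-1/2}$. Tile $\R^n$ by cubes $B$ of side $r$. Apply H\"older's inequality on $B$, and then Lemma \ref{lem:decoupling} to the functions $\psi_Bu_\theta$, with $\psi_B$ as in Appendix \ref{app:tools}. Summing over $B$ gives
\[
\int|u|^2w\lesssim r^{\frac m{2p}+\varepsilon}\sum_\theta\sum_Bc_B\|u_\theta\|_{L^q(B)}^2,\qquad
c_B=\sum_{k\in\Z^n}(1+|k|)^{-10n}\|w\|_{L^p(B+rk)}.
\]
By duality there are weights $w_\theta$ such that, for every $B$,
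\[
\|w_\theta\|_{L^p(B)}=c_B,\qquad c_B\|u_\theta\|_{L^q(B)}^2\le2\int_B|u_\theta|^2w_\theta.
\]
An $r^2$-tube has width $r$, so the cubes meeting it are covered by boundedly many parallel tubes. Hence $[w_\theta]_{r^2}\lesssim[w]_{r^2}$.

The rescaling \eqref{eq:parabolic} with $h=r^{-1/2}$ changes the spectral thickness from $r^{-2}$ to $r^{-1}$. In physical space it is the map $(x,t)\mapsto(h(x+t\nabla\phi(\xi_\theta)),h^2t)$, under which $r$-tubes pull back to $r^2$-tubes. Therefore
\[
\int|u_\theta|^2w_\theta\le\Wc(r)[w_\theta]_{r^2}\|u_\theta\|_2^2.
\]
Sum over $\theta$ to conclude.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
Fix $j$ with $n2^{-j}\le\varepsilon$. Applying Lemma \ref{lem:weighted} $j$ times gives
\[
\Wc(R)\lesssim R^{\frac m{2p}+2\varepsilon}
\]
whenever $R$ is a power of $K^{2^{j+1}}$. A normalised weight has $[w]_R\lesssim R^{-1/p}$, and
\[
1-\frac1p+\frac m{2p}=\frac d{d+2-m}.
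\]
By Lemma \ref{lem:basic}(iv), the proposition holds uniformly for $\phi\in\Fc$ and these $R$, with $2\varepsilon$ in place of $\varepsilon$. Other values of $R$ are handled by rounding down.

Now let $\phi$ be as in the statement. By compactness of $\Hc$ and uniform continuity of $\nabla^2\phi$, we can cover $[0,1]^d$ by boundedly many small parallelepipeds, on each of which $\phi$ rescales into one of finitely many classes $\Fc$. Apply Lemma \ref{lem:basic}(i)--(ii).
\end{proof}

\subsection{Graphs of finite type}

\begin{prop}\label{prop:type}
For each $d\ge2$ there is $c(d)>0$ with the following property. Suppose that $\|\phi\|_{C^d([-1,2]^d)}\le\Lambda$ and that
\begin{equation}\label{eq:sublevel}
\big|\{\xi\in[-1,2]^d:|\nabla\phi(\xi)-v|\le\delta\}\big|\le\Lambda\delta^{1/d}\qquad(v\in\R^d,\ \delta>0).
\end{equation}
Then $\Mc(\phi,R)\lesssim_\Lambda R^{1-c(d)}$ for all $R\ge1$.
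\end{prop}

In this subsection constants may depend on $\Lambda$, but exponents depend only on $d$. The proof uses the broad--narrow method of Bourgain and Guth \cite{BG}. It also uses an induction on scales like those of \cite{BCT,Guth} for multilinear restriction and Kakeya. The full $C^d$ regularity enters only through the following lemma.

\begin{lemma}\label{lem:sard}
Let $\delta>0$, and let $\beta\subseteq\R^d$ be a box with side lengths $\ell_1,\dots,\ell_d\lesssim\delta^{1/d}$. Suppose that $\|\varphi\|_{C^d(\beta)}\lesssim1$. Then
\[
\varphi\big(\{\xi\in\beta:\ \ell_j|\partial_j\varphi(\xi)|\lesssim\delta\text{ for all }j\}\big)
\]
can be covered by $O(1)$ intervals of length $\delta$.
\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of $\varphi$ of degree $d-1$ at a point of $\beta$. On $\beta$ we have $|\varphi-P|\lesssim\delta$ and $\ell_j|\partial_j(\varphi-P)|\lesssim\delta$. After $\beta$ is rescaled to the unit cube, $|\nabla P|\lesssim\delta$ at the points in question. Apply Yomdin's theorem (Appendix \ref{app:tools}).
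\end{proof}

For an affine subspace $V\subseteq\R^d$ and $0<\delta\le1$, define
\[
\Gamma(V,\delta)=\big\{(\xi,\tau):\ \dist(\xi,[0,1]^d)\le\delta,\ |\tau-\phi(\xi)|\le\delta,\ \dist(\nabla\phi(\xi),V)\le\delta\big\}.
\]
By Lemma \ref{lem:basic}(iv), Proposition \ref{prop:type} is the case $k=d$ of the next lemma.

\begin{lemma}\label{lem:induction}
For $0\le k\le d$ there is $\gamma_k=\gamma_k(d)>0$ with the following property. If $r\ge1$, $\dim V=k$, $u$ has spectrum in $\Gamma(V,1/r)$, and $w$ is normalised, then
\[
\int|u|^2w\lesssim r^{-\gamma_k}\|u\|_2^2.
\]
The constant does not depend on $V$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large and $u\ne0$. Subtracting a bounded linear function from $\phi$ and rotating, we may assume that $V=\R^k\times\{0\}$. Write $\xi=(\xi',\xi'')$ and $x=(x',x'')$ accordingly, so that $|\nabla''\phi|\le1/r$ on the spectrum of $u$. Let $\rho\sim r^{1/d}$ be a power of $2$.

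\smallskip
\noindent\textbf{The case $k=0$.} Tile $\R^d$ by cubes of side $1/\rho$. If one of them meets the $\xi$-projection of the spectrum, then $|\nabla\phi|\lesssim1/\rho$ throughout it. By \eqref{eq:sublevel} there are $O(\rho^{d-1/d})$ such cubes. By Lemma \ref{lem:sard}, each contributes $O(1)$ intervals of length $1/r$ to the $\tau$-projection of the spectrum. Lemma \ref{lem:basic}(iii) now gives the result with $\gamma_0=1/d^2$.

\smallskip
\noindent\textbf{The inductive step.} Let $k\ge1$. Tile $\R^n$ by cubes $B$ of side $r$, and replace $u$ and $w$ by $\psi_Bu$ and $\ind_Bw$. Since $\sum_B|\psi_B|^2\lesssim1$, we may thus assume that $w$ is supported in one cube of side $r$. The spectrum of $u$ now lies in $\Gamma(V,O(1/r))$.

Let $\eta=\eta(d)>0$ be small, and choose powers of $2$
\[
H\sim r^\eta,\qquad K\sim r^{\eta^2}.
\]
Partition $\R^k$ into cubes $\nu$ of side $1/H$. Let $u_\nu$ be the part of $u$ with frequencies satisfying $\nabla'\phi(\xi)\in\nu$. There are $O(H^k)$ nonzero parts. From now on, $B$ ranges over the dyadic cubes of side $H$ in $\R^n$. Call $\nu$ \emph{significant} for $B$ if
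\[
\int_B|u_\nu|^2w\ge H^{-3d}\int_B|u|^2w.
\]
Let $u_B$ be the sum of the significant parts. By the triangle inequality, $\int_B|u|^2w\le4\int_B|u_B|^2w$.

Call $B$ \emph{narrow} if the centres of its significant cubes lie within $1/K$ of an affine subspace $V_B\subseteq V$ of dimension $k-1$. Then $\psi_Bu_B$ has spectrum in $\Gamma(V_B,O(1/K))$. Since $\nabla\phi$ is Lipschitz, the spectra of the functions $\psi_Bu_\nu$ have bounded overlap. The inductive hypothesis gives
\begin{equation}\label{eq:narrow}
\sum_{B\text{ narrow}}\int_B|u|^2w\lesssim K^{-\gamma_{k-1}}\sum_B\sum_\nu\|\psi_Bu_\nu\|_2^2\lesssim K^{-\gamma_{k-1}}\|u\|_2^2.
\end{equation}

If $B$ is not narrow, a greedy choice gives significant cubes $\nu_0,\dots,\nu_k$ whose centres satisfy
\begin{equation}\label{eq:transverse}
|\det(v_1-v_0,\dots,v_k-v_0)|\ge K^{-k}.
\end{equation}
There are $H^{O(1)}$ such tuples. Fix one, and write $u_i=u_{\nu_i}$. We will prove that
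\begin{equation}\label{eq:broad}
\sum_B\min_{0\le i\le k}\int_B|u_i|^2w\lesssim r^{-\frac1{2d}+O(\eta)}\|u\|_2^2.
\end{equation}
Together with \eqref{eq:narrow}, this proves the lemma with $\gamma_k=\min\{\eta^2\gamma_{k-1},1/(4d)\}$, provided $\eta$ is small enough.

\smallskip
\noindent\textbf{Square functions.} Let $\lambda$ be a power of $H$ with $H\le\lambda\le r/H$. Partition frequency space into the boxes
\[
P=\{(\xi,\tau):\ \xi\in\beta,\ \tau-v_i\cdot\xi'\in I\}.
\]
Here $\beta$ is a dyadic box with sides $1/\lambda$ in the variables $\xi'$ and $1/\rho$ in the variables $\xi''$, and $I$ is a dyadic interval of length $1/(\lambda H)$. For fixed $i$, these partitions are nested as $\lambda$ increases. Write $u_i=\sum_Pu_{i,P}$ accordingly, and put
\[
S_{i,\lambda}=\sum_P|u_{i,P}|^2,\qquad G_{i,\lambda}=S_{i,\lambda}*\omega_\lambda,
\]
where
\[
\omega_\lambda(x',x'',t)=\lambda^{-k-1}\rho^{k-d}\Big(1+\frac{|(x',t)|}\lambda\Big)^{-10n}\Big(1+\frac{|x''|}\rho\Big)^{-10n}.
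\]

\begin{claim}\label{claim:sheets}
Over each $\beta$, only $O(1)$ of the functions $u_{i,P}$ are nonzero.
\end{claim}

\begin{proof}
Take $\varphi=\phi-v_i\cdot\xi'$ and $\delta=1/(\lambda H)\ge1/r$. We have $\lambda^{-d}\le\lambda^{-2}\le\delta$ and $\rho^{-d}\lesssim\delta$. On the spectrum of $u_i$,
\[
\lambda^{-1}|\nabla'\varphi|\lesssim\delta,\qquad\rho^{-1}|\nabla''\varphi|\lesssim\delta,\qquad|\tau-v_i\cdot\xi'-\varphi(\xi)|\lesssim\delta.
\]
The claim follows from Lemma \ref{lem:sard}.
\end{proof}

Use local orthogonality \eqref{eq:orthogonality} between different boxes $\beta$, and Cauchy--Schwarz over the $O(1)$ pieces above each of them. This gives
\begin{equation}\label{eq:refine}
|u_i|^2*\omega_H\lesssim G_{i,H},\qquad
S_{i,\lambda}*\omega_{\lambda H}\lesssim G_{i,\lambda H}\quad(\lambda H^2\le r).
\end{equation}
For the next claim, fix $x''$ and regard the $G_{i,\lambda}$ as functions of $(x',t)\in\R^{k+1}$.

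\begin{claim}\label{claim:multilinear}
We have
\[
\Big\|\prod_{i=0}^kG_{i,H}^{1/(k+1)}\Big\|_{L^{(k+1)/k}(\R^{k+1})}\lesssim r^{-1+O(\eta)}\sum_{i=0}^k\|G_{i,\lambda_*}\|_{L^1(\R^{k+1})},
\]
where $\lambda_*$ is the largest power of $H$ not exceeding $r/H$.
\end{claim}

\begin{proof}
Put $N_\lambda=\int\prod_iG_{i,\lambda}^{1/k}\dd x'\dd t$. We first show that $N_\lambda\lesssim KN_{\lambda H}$ for $\lambda<\lambda_*$. Let $U\subseteq\R^{k+1}$ be a cube of side $\lambda H$. Let $\pi_i(x',t)=x'+tv_i$, and let $h_i(y)$ be the supremum of $G_{i,\lambda}$ on $U\cap\pi_i^{-1}(y)$, or zero if this set is empty.

On every line with direction $(-v_i,0,1)$, the function $u_{i,P}$ has spectrum in an interval of length $1/(\lambda H)$. We apply \eqref{eq:constancy} along these lines, sum over $P$, and convolve with $\omega_\lambda$. For $z\in\R^{k+1}$ this gives
\[
G_{i,\lambda}(z)\lesssim\frac1{\lambda H}\int_\R G_{i,\lambda}\big(z+t(-v_i,1)\big)\Big(1+\frac{|t|}{\lambda H}\Big)^{-10n}\dd t.
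\]
Integrating over the fibres of $\pi_i$ and using \eqref{eq:refine}, we get
\begin{align*}
\int h_i&\lesssim\frac1{\lambda H}\int_{\R^{k+1}}G_{i,\lambda}(z)\Big(1+\frac{\dist(z,U)}{\lambda H}\Big)^{-10n}\dd z\\
&\lesssim(\lambda H)^k\inf_U\,(S_{i,\lambda}*\omega_{\lambda H})\lesssim(\lambda H)^k\inf_UG_{i,\lambda H}.
\end{align*}
The Loomis--Whitney inequality \eqref{eq:LW} and \eqref{eq:transverse} now yield
\[
\int_U\prod_iG_{i,\lambda}^{1/k}\le K\prod_i\|h_i\|_1^{1/k}\lesssim K\int_U\prod_iG_{i,\lambda H}^{1/k}.
\]
Summing over $U$ gives $N_\lambda\lesssim KN_{\lambda H}$.

There are $O(1/\eta)$ steps from $H$ to $\lambda_*$, so $N_H\lesssim r^{O(\eta)}N_{\lambda_*}$. Finally, $G_{i,\lambda_*}$ is comparable to a constant on each cube of side $\lambda_*$. Hence $\|G_{i,\lambda_*}\|_{(k+1)/k}\lesssim\lambda_*^{-1}\|G_{i,\lambda_*}\|_1$. The claim follows from H\"older's inequality and $\lambda_*>r/H^2$.
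\end{proof}

\noindent\textbf{Proof of \eqref{eq:broad}.} Put $J=H^k\rho^{d-k}$. By Claim \ref{claim:sheets}, $S_{i,H}$ has $O(J)$ nonzero terms. Cauchy--Schwarz and \eqref{eq:constancy} give $|u_i|^2\lesssim JG_{i,H}$.

Tile $\R^n$ by dyadic boxes $\Delta$ with sides $H$ in $(x',t)$ and $\rho$ in $x''$. Each is a union of cubes $B$. The last inequality, the first inequality in \eqref{eq:refine}, and the bound $w\le1$ imply
\[
\int_\Delta|u_i|^2w\lesssim\min\Big\{|\Delta|,\ J\int_\Delta w\Big\}\inf_\Delta G_{i,H}.
\]
Hence the left side of \eqref{eq:broad} is at most a constant times
\[
\int W\prod_iG_{i,H}^{1/(k+1)},\qquad W=\sum_\Delta\min\Big\{1,\ \frac J{|\Delta|}\int_\Delta w\Big\}\ind_\Delta.
\]
The weight $w$ is supported in a cube of side $r$ and satisfies $\int w(x,t)\dd t\le1$. Thus, for each $x''$,
\[
\int W^{k+1}\dd x'\dd t\le\int W\dd x'\dd t\lesssim Jr^k.
\]
Apply H\"older's inequality and Claim \ref{claim:multilinear} for each $x''$, and then integrate in $x''$. By Plancherel, $\int_{\R^n}G_{i,\lambda_*}\lesssim\|u\|_2^2$. We obtain the bound
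\[
(Jr^k)^{\frac1{k+1}}r^{-1+O(\eta)}\|u\|_2^2\lesssim r^{-\frac k{d(k+1)}+O(\eta)}\|u\|_2^2.
\]
Since $k\ge1$, this proves \eqref{eq:broad}, and with it the lemma and Proposition \ref{prop:type}.
\end{proof}

\section{Proofs of Theorems \ref{thm:regularity} and \ref{thm:generic}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:regularity}(a)]
We prove a more general statement. Let $\Sigma_0$ be a compact smooth hypersurface whose interior contains an open piece of an affine $m$-plane, $m\ge1$. Then $\Sigma_0$ has arbitrarily small $C^s$ perturbations $\Sigma$ with
\begin{equation}\label{eq:mplane}
\Cc_\Sigma(R)\ge R^{\min\{1,\,m/s\}-o(1)}.
\end{equation}
The theorem is the case $m=d$, with $\Sigma_0$ closed.

After a rigid motion, $\Sigma_0$ contains a neighbourhood of the origin in $\R^m\times\{0\}$. For large integers $\nu$, put $z_\nu=\nu^{-1}\mathbf e_1$ and $\ell_\nu=(100n\nu^2)^{-1}$. The balls $B(z_\nu,2n\ell_\nu)$ are disjoint. Fix $\chi\in C_c^\infty(B_{2n})$ equal to $1$ on $[0,1]^n$.

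Apply Proposition \ref{prop:scramble} with $J_1=\dots=J_m=J$, the other $J_l$ equal to zero, and $A_0$ the whole grid. Then
\[
T=J\max\{m,s\},\qquad\#A_0=M^{mJ}.
\]
Take $M=4\lceil2^{\nu/T}\rceil$, and set
\[
\Psi_\nu(z)=\ell_\nu\,(\chi\Psi)\big((z-z_\nu)/\ell_\nu\big).
\]
For fixed $J$, the proposition applies for all large $\nu$, and $\|\Psi_\nu\|_{C^s}\lesssim_J\nu^{2s}2^{-\nu/T}$. Now let $J=J(\nu)$ tend to infinity so slowly that the proposition still applies, $\|\Psi_\nu\|_{C^s}\le\nu^{-2}$, and all constants depending on $J$ are $2^{o(\nu)}$. Define
\[
\Sigma=\Big(\id+\sum_{\nu\ge\nu_0}\Psi_\nu\Big)(\Sigma_0).
\]
This is a $C^s$ hypersurface, which tends to $\Sigma_0$ as $\nu_0\to\infty$. For each $\nu\ge\nu_0$, it contains the corresponding set $z_\nu+\ell_\nu g(A)$.

Apply Proposition \ref{prop:transfer} and Remark \ref{rmk:caps} to $\ell_\nu g$, with $L=(2M)^\kappa$ and $R_\nu=M^{T+\kappa}/\ell_\nu$. Since $\kappa/T\to0$, we have $R_\nu=2^{\nu+o(\nu)}$ and
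\[
\Cc_\Sigma(R_\nu)\gtrsim8^{-D}(2M)^{-2\kappa}M^{mJ}=R_\nu^{\,m/\max\{m,s\}-o(1)}.
\]
As $\Cc_\Sigma$ is nondecreasing, \eqref{eq:mplane} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regularity}(b)]
By Lemma \ref{lem:basic}, it suffices to bound $\Mc(\phi,R)$ for $\phi\in C^s([-1,2]^d)$. Put $k=\max\{2,d\}$. If $d\ge2$ and $s\le d$, the trivial bound suffices. If $d=1$ and $s=2$, use Proposition \ref{prop:null} with $m=1$. So we may assume $s>k$.

Set $c_d=1-d/3$ for $d\le2$, and $c_d=\min\{c(d),1/(d+1)\}$ for $d\ge3$. Since $1-c_d\ge d/(k+1)$, we may also assume $s\le k+1$.

Let $\Lambda$ be a large constant depending on $\phi$, and let $h_0\sim R^{-1/s}$ be dyadic. Subdivide $[0,1]^d$ dyadically. Stop at a cube $\theta=\xi_\theta+[0,h]^d$ as soon as $h=h_0$ or
\begin{equation}\label{eq:stop}
\max_{2\le j\le k}h^{j-s}|\nabla^j\phi(\xi_\theta)|\ge\Lambda.
\end{equation}
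For each stopping cube, consider the function on $[-1,2]^d$ given by
\[
\phi_\theta(\xi)=h^{-s}\big(\phi(\xi_\theta+h\xi)-\phi(\xi_\theta)-h\nabla\phi(\xi_\theta)\cdot\xi\big).
\]
The H\"older seminorm of order $s-k$ of $\nabla^k\phi_\theta$ is at most that of $\nabla^k\phi$. Let $P_\theta$ be the Taylor polynomial of $\phi_\theta$ of degree $k$ at the origin. Then $\|\phi_\theta-P_\theta\|_{C^k}\lesssim_\phi1$, independently of $\Lambda$. The parent of $\theta$, if there is one, fails \eqref{eq:stop}. By Taylor's theorem, the coefficients of $P_\theta$ are therefore $O_\phi(\Lambda)$. So the functions $\phi_\theta$ are uniformly bounded in $C^k$, with uniformly H\"older $k$th derivatives. We claim that, for every $\varepsilon>0$,
\begin{equation}\label{eq:piece}
\Mc(\phi_\theta,Rh^s)\lesssim(Rh^s)^{1-c_d+\varepsilon}.
\end{equation}

If $h=h_0$, this is Lemma \ref{lem:basic}(iii). Otherwise \eqref{eq:stop} holds, and $P_\theta$ has a coefficient of size $\gtrsim\Lambda$. By equivalence of norms on polynomials modulo affine functions, $\max_{2\le j\le k}|\nabla^jP_\theta|\gtrsim\Lambda$ at every point of $[-1,2]^d$. For large $\Lambda$ we deduce that
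\[
\max_{2\le j\le k}|\nabla^j\phi_\theta|\ge1\quad\text{on }[-1,2]^d.
\]
If $d\le2$, the Hessian of $\phi_\theta$ thus stays in a fixed compact set of nonzero matrices. These have null index at most $d-1$, and Proposition \ref{prop:null} gives \eqref{eq:piece}.

If $d\ge3$, split $[-1,2]^d$ into boundedly many cubes, on each of which $|\partial_v^j\phi_\theta|\gtrsim1$ for some fixed unit vector $v$ and some $2\le j\le d$. Apply the sublevel estimate \eqref{eq:vdC} to $\partial_v\phi_\theta$ along the lines parallel to $v$. This gives \eqref{eq:sublevel} with a uniform constant, and Proposition \ref{prop:type} gives \eqref{eq:piece}.

There are at most $h^{-d}$ stopping cubes of side $h$. By Lemma \ref{lem:basic}(i)--(ii),
\[
\Mc(\phi,R)\lesssim\sum_{\substack{h\text{ dyadic}\\h_0\le h\le1}}h^{-d}(Rh^s)^{1-c_d+\varepsilon}\lesssim R^{2\varepsilon}\max\{R^{d/s},R^{1-c_d}\}.\qedhere
\]
\end{proof}

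\begin{proof}[Proof of Theorem \ref{thm:generic}]
The bound \eqref{eq:trichotomy} is trivial if $m_\Sigma=2$. Otherwise it follows from Proposition \ref{prop:null} and Lemma \ref{lem:basic}, after covering $\Sigma$ by finitely many graphs.

Write $a(\Sigma)=d/(d+2-m_\Sigma)$. For a positive rational $b$ and an integer $j\ge1$, let $\Oc_{b,j}$ be the set of embeddings whose image satisfies $\Cc_\Sigma(R)>R^b$ for some $R>j$. This set is open. Indeed, for a fixed weight and a fixed function on the underlying manifold, both sides of the inequality defining $\Cc_\Sigma(R)$ depend continuously on the embedding. We will show that
\begin{equation}\label{eq:dense}
\Sigma\in\overline{\Oc_{b,j}}\qquad\text{whenever }b<a(\Sigma).
\end{equation}
This suffices, because the countably many sets $\overline{\Oc_{b,j}}\setminus\Oc_{b,j}$ are nowhere dense, and outside their union \eqref{eq:dense} gives $\alpha_\Sigma\ge a(\Sigma)$.

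If $m_\Sigma=0$, then \eqref{eq:dense} is the case $k=2$ of the theorem of Cairo and Zhang \cite{CZ} quoted in the introduction. If $m_\Sigma=2$, choose a point where the second fundamental form vanishes on a $2$-plane. If $m_\Sigma=1$, consider the open set on which this form is definite. It is nonempty, since it contains a point farthest from the origin, and it is not all of $\Sigma$. Choose a boundary point of this set. There the form is semidefinite and degenerate, so its kernel is one-dimensional.

Near the chosen point, write $\Sigma$ as the graph of a function $\phi$ over its tangent plane. Let $Q$ be the quadratic Taylor polynomial of $\phi$. Replace $\phi$ by $\phi-\chi(\xi/h)(\phi-Q)$, where $\chi$ is a bump function equal to $1$ near the origin. As $h\to0$, the change tends to zero in $C^2$. It therefore suffices to show that the resulting hypersurface $\Sigma_0$ lies in $\overline{\Oc_{b,j}}$. It contains $S(Z)$, where $S$ is an invertible affine map and $Z\subseteq[0,1)^n$ is as follows.

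\smallskip
\noindent\textbf{Case 1}: $m_\Sigma=2$. Here $Z=[0,1)^2\times\{0\}$. Take $J_1=J_2=J$ and the other $J_l$ equal to zero. With $s=2$ in \eqref{eq:parameters} we have $T=2J$, and $Z$ contains $M^{2J}$ grid points.

\smallskip
\noindent\textbf{Case 2}: $m_\Sigma=1$. Here $Z=\{z\in[0,1)^n:z_n=z_2^2+\dots+z_d^2\}$. Take
\[
J_1=(d+1)J,\qquad J_2=\dots=J_d=J,\qquad J_n=2J.
\]
With $s=2$ we have $T=2(d+1)J$, and $Z$ contains $\gtrsim M^{2dJ}$ grid points.

\smallskip
In both cases, the set $A_0$ of grid points in $Z$ has size $\gtrsim M^{a(\Sigma)T}$. Fix $J$ so large that $a(\Sigma)T-2\kappa>b(T+\kappa)$. Take $\Psi$ from Proposition \ref{prop:scramble}, and put
\[
\Sigma_M=S\circ(\id+\Psi)\circ S^{-1}(\Sigma_0).
\]
Then $\Sigma_M\to\Sigma_0$ in $C^2$ as $M\to\infty$, and $\Sigma_M$ contains $S(g(A))$. The map $S$ changes slab widths by a bounded factor. Proposition \ref{prop:transfer} gives
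\[
\Cc_{\Sigma_M}(M^{T+\kappa})\gtrsim_{\Sigma_0,J}M^{a(\Sigma)T-2\kappa}.
\]
Hence $\Sigma_M\in\Oc_{b,j}$ for all large $M$, which proves \eqref{eq:dense}.
\end{proof}

Nonvanishing curvature does not prevent the largest possible loss. The graph of $\xi_1\xi_3+\xi_2\xi_4$ in $\R^5$ contains a $2$-plane. By \eqref{eq:mplane}, it has arbitrarily small $C^2$ perturbations with $\Cc_\Sigma(R)=R^{1-o(1)}$, and these still have nonzero Gaussian curvature. By Theorem \ref{thm:regularity}(b), the unperturbed quadric has $\alpha_\Sigma<1$.

Two questions are left open. First, for $d\ge2$ we do not know whether Theorem \ref{thm:regularity} holds with $c_d=2/(d+2)$, which would extend the sharp range to $s\le d+2$. Second, closedness is used in Theorem \ref{thm:generic} to find a parabolic point. A patch with boundary may instead have nonzero curvature and null index $1$ everywhere. The construction in Case 2, applied to a cylinder of dimension $d-1$, then shows that the generic exponent lies between $(d-1)/d$ and $d/(d+1)$. We have not determined its value.

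\appendix
\section{Standard tools}\label{app:tools}

\noindent\textbf{Localisation.}
For a box $B$, let $B^*$ be the dual box centred at the origin. There is a Schwartz function $\psi_B$, rapidly decaying away from $B$, with spectrum in $B^*$ and $|\psi_B|\ge1$ on $B$. For a tiling by translates of $B$ we have $\sum_B|\psi_B|^2\lesssim1$.

Let $\omega$ be an $L^1$-normalised weight adapted to $B$, centred at the origin, with fixed polynomial decay. If $F$ has spectrum in a translate of a bounded dilate of $B^*$, then
\begin{equation}\label{eq:constancy}
|F|^2\lesssim|F|^2*\omega.
\end{equation}
This follows by writing $F$ as its convolution with a reproducing kernel and using Cauchy--Schwarz. If the sets $\operatorname{supp}\hat F_j+B^*$ have bounded overlap, then
\begin{equation}\label{eq:orthogonality}
\Big|\sum_jF_j\Big|^2*\omega\lesssim\sum_j|F_j|^2*\omega.
\end{equation}
This follows by applying Plancherel's theorem to $\psi_{B'}\sum_jF_j$ for the translates $B'$ of $B$, and summing with weights.

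\medskip
\noindent\textbf{Decoupling} (Bourgain and Demeter \cite{BD15}).
Let $k\ge1$ and $q=2(k+2)/k$. Let $\theta$ range over a partition of $[0,1]^k$ into cubes of side $1/K$. Suppose that $u_\theta$ has spectrum in $\{\xi\in3\theta,\ |\tau-|\xi|^2|\le CK^{-2}\}$. Then
\begin{equation}\label{eq:BD}
\Big\|\sum_\theta u_\theta\Big\|_{L^q(\R^{k+1})}^2\lesssim_{C,\varepsilon}K^\varepsilon\sum_\theta\|u_\theta\|_{L^q(\R^{k+1})}^2.
\end{equation}

\medskip
\noindent\textbf{Near-critical values of polynomials} (Yomdin \cite{Yomdin}; see also \cite{YC}).
Let $P$ be a real polynomial of degree at most $k$ on $\R^d$, and let $\delta>0$. Then
\[
P\big(\{\xi\in[0,1]^d:|\nabla P(\xi)|\le\delta\}\big)
\]
can be covered by $C(d,k)$ intervals of length $\delta$. The constant does not depend on the coefficients of $P$.

\medskip
\noindent\textbf{The Loomis--Whitney inequality} \cite{LW}.
Let $k\ge1$, and let $v_0,\dots,v_k\in\R^k$ be affinely independent. After a linear change of variables, the inequality states that, for $h_i\ge0$,
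\begin{equation}\label{eq:LW}
\int_{\R^{k+1}}\prod_{i=0}^kh_i(x+tv_i)^{1/k}\dd x\dd t\le|\det(v_1-v_0,\dots,v_k-v_0)|^{-1/k}\prod_{i=0}^k\|h_i\|_1^{1/k}.
\end{equation}

\medskip
\noindent\textbf{Sublevel sets} (see \cite{CCW}).
If $k\ge1$ and $F$ is a real $C^k$ function with $|F^{(k)}|\ge1$ on an interval $I$, then
\begin{equation}\label{eq:vdC}
|\{y\in I:|F(y)-a|\le\delta\}|\lesssim_k\delta^{1/k}\qquad(a\in\R,\ \delta>0).
\end{equation}

\begin{thebibliography}{99}

\bibitem{BRV} J. A. Barcel\'o, A. Ruiz and L. Vega, \emph{Weighted estimates for the Helmholtz equation and some applications}, J. Funct. Anal. \textbf{150} (1997), 356--382.

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

\bibitem{BD15} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

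\bibitem{BD17} J. Bourgain and C. Demeter, \emph{Decouplings for curves and hypersurfaces with nonzero Gaussian curvature}, J. Anal. Math. \textbf{133} (2017), 279--311.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{Cairo} H. Cairo, \emph{A counterexample to the Mizohata--Takeuchi conjecture}, arXiv:2502.06137.

\bibitem{CFKOZZ} H. Cairo, I. G. Fenves, V. Kova\v c, I. Oliveira, D. Zakharov and R. Zhang, \emph{Power loss for the local Mizohata--Takeuchi estimate on smooth hypersurfaces}, arXiv:2611.22465.

\bibitem{CZ} H. Cairo and R. Zhang, \emph{Power loss for the Mizohata--Takeuchi conjecture on $C^k$ convex hypersurfaces}, arXiv:2512.08064.

\bibitem{CCW} A. Carbery, M. Christ and J. Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. \textbf{12} (1999), 981--1015.

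\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. \textbf{40} (2024); arXiv:2302.11877.

\bibitem{Fenves} I. G. Fenves, \emph{Cusp excursions, lattice points on manifolds, and the Mizohata--Takeuchi conjecture}, arXiv:2606.27020.

\bibitem{Guth} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. \textbf{158} (2015), 147--153.

\bibitem{KW} J. Kim and L. Wang, \emph{A Mizohata--Takeuchi-type estimate for the hyperbolic paraboloid}, arXiv:2610.07909.

\bibitem{LW} L. H. Loomis and H. Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{55} (1949), 961--962.

\bibitem{Ortiz} A. Ortiz, \emph{A sharp weighted Fourier extension estimate for the cone in $\R^3$ based on circle tangencies}, arXiv:2307.11731.

\bibitem{Stein} E. M. Stein, \emph{Some problems in harmonic analysis}, Proc. Sympos. Pure Math. \textbf{35}, Part 1, Amer. Math. Soc., 1979, 3--20.

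\bibitem{Whitney} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. \textbf{1} (1935), 514--517.

\bibitem{Yomdin} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. \textbf{264} (1983), 495--515.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. \textbf{1834}, Springer, 2004.

\end{thebibliography}

\end{document}
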